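\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,lmodern}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\rdr}{\,r\,\mathrm dr}
\newcommand{\sA}{\mathscr A}
\newcommand{\sJ}{\mathscr J}
\newcommand{\cN}{\mathcal N}

\title[On the Payne--P\'olya--Weinberger conjecture]
{On the Payne--P\'olya--Weinberger conjecture\\
with and without magnetic fields in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ratio of any two consecutive Dirichlet eigenvalues of a bounded
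planar open set is at most the ratio of the first two eigenvalues of a disk.
This was conjectured by Payne, P\'olya and Weinberger in 1956 and, to our
knowledge, was known only for the first three ratios. The same sharp bound holds
for the magnetic Dirichlet Laplacian with a homogeneous field of any strength,
and we determine all cases of equality. The proof uses no symmetrization. It
inserts a vortex into the span of the first $n$ eigenfunctions, at a point
selected by the winding number of a determinant. We also obtain a universal
bound which improves as the field becomes large.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Sharp geometric bounds are available for the lowest eigenvalue of many operators.
The Faber--Krahn inequality and its magnetic version, due to
Erd\H{o}s~\cite{Erdos}, are standard examples; see~\cite{H} for an overview.
Sharp bounds which hold for eigenvalues of every index are much rarer. In strong
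magnetic fields, the numerics of Baur~\cite{Baur} led to the conjecture that the
disk minimizes each Dirichlet eigenvalue at fixed area, and Lotoreichik and
Morin~\cite{LM} showed that minimizers approach a disk as the field grows.
Without a field, Tang and Wang~\cite{TW} recently proved P\'olya's inequality
for all eigenvalues of simply-connected planar domains.

A classical problem of this type concerns the quotient of consecutive
eigenvalues. Payne, P\'olya and Weinberger~\cite{PPW} proved that
$\lambda_{n+1}\le3\lambda_n$ for every planar membrane and every $n$. They
conjectured that the best constant is the value of $\lambda_2/\lambda_1$ for the
disk. Ashbaugh and Benguria settled the case $n=1$ in~\cite{AB92}, and they
reached $n=2$ and $n=3$ by applying their theorem in the nodal domains of the
second eigenfunction~\cite{AB91,AB93}. This argument does not continue, because a
high eigenfunction may have only two nodal domains. The cases $n\ge4$ are
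discussed as an open problem in~\cite{A99} and~\cite[Chapter 6]{H}, and we are not
aware of a later solution. With a magnetic field, the commutator methods behind
the constant $3$ remain available~\cite{HS}; see also~\cite{FLM}. Nodal domains,
however, are lost, since the eigenfunctions are complex-valued.

In this paper we prove the conjecture for all $n$, together with its analogue for
homogeneous magnetic fields. The two results share one proof, and the idea behind
it is a magnetic one even when the field vanishes.

\subsection{Statement of the results}
Let $\Omega\subset\R^2$ be a bounded non-empty open set. We make no assumption on
its boundary or its topology. For $B\ge0$ we consider the magnetic Dirichlet
Laplacian
\[
 \mathscr H_{\Omega,B}u:=-(\nabla-i\mathbf A)^2u,\qquad
 \operatorname{dom}\mathscr H_{\Omega,B}:=\{u\in H^1_0(\Omega)\colon\Delta u\in L^2(\Omega)\},
\]
where $\mathbf A=\frac B2(-x_2,x_1)$. Its eigenvalues, counted with
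multiplicities, are denoted by
\[
 0<\lambda_1(\Omega,B)\le\lambda_2(\Omega,B)\le\cdots .
\]
In contrast with~\cite{LM}, we do not subtract $B$ from the operator, so that
$\lambda_1(\Omega,B)\ge B$. Let $\D$ be the disk of radius one, and let
$j_{\nu,l}$ be the $l$-th positive zero of the Bessel function $J_\nu$. We set
\[
 K:=\frac{\lambda_2(\D,0)}{\lambda_1(\D,0)}=\frac{j_{1,1}^2}{j_{0,1}^2}=2.5387\ldots
\]

\begin{conjecture}[\cite{PPW}]\label{conj}
For every bounded planar domain $\Omega$ and every $n\in\mathbb N$, one has
$\lambda_{n+1}(\Omega,0)\le K\lambda_n(\Omega,0)$.
\end{conjecture}

Our main theorem contains this conjecture as the case $B=0$.

\begin{theorem}\label{thm.1}
Let $\Omega\subset\R^2$ be a bounded non-empty open set. Then, for all $B\ge0$
and all $n\in\mathbb N$,
\begin{equation}\label{eq.main}
 \frac{\lambda_{n+1}(\Omega,B)}{\lambda_n(\Omega,B)}\le K.
\end{equation}
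Equality holds if and only if $B=0$ and, up to a set of zero capacity, $\Omega$
is the disjoint union of $n$ disks of the same radius $R$ and of an open set
$\Omega'$ which is empty or satisfies $\lambda_1(\Omega',0)\ge j_{1,1}^2/R^2$.
\end{theorem}

In particular, the inequality is strict for connected $\Omega$ when $n\ge2$.
Nevertheless, the constant $K$ is optimal for each fixed $n$ and $B$, even among
simply-connected domains. To see this, one joins $n$ equal disks in a chain by
thin channels and then shrinks the resulting domain, using the scaling law
\begin{equation}\label{eq.scaling}
 t^2\lambda_n(t\Omega,B)=\lambda_n(\Omega,t^2B),\qquad t>0.
\end{equation}
Inequality~\eqref{eq.main} also holds in the presence of a non-negative electric
potential, see Remark~\ref{rem.V}. We emphasize that the result is
two-dimensional. We do not prove its analogue in higher dimensions, nor the
stronger inequality $\lambda_{2n}\le K\lambda_n$ proposed by Ashbaugh and Benguria
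(see~\cite{A99}).

For large fields, a variant of the commutator argument of~\cite{PPW,HS} gives more.

\begin{theorem}\label{thm.2}
Under the same assumptions, and with $\lambda_n=\lambda_n(\Omega,B)$,
\[
 \lambda_{n+1}-\lambda_n\le\lambda_n-B+\sqrt{\lambda_n^2-B^2}.
\]
\end{theorem}

Thus the ratio $\lambda_{n+1}/\lambda_n$ tends to one, uniformly in $\Omega$ and
$n$, as $\lambda_n/B$ tends to one. We use Theorem~\ref{thm.2} to restrict the
range of $B$ in the proof of Theorem~\ref{thm.1}. That proof has three
ingredients.
\begin{itemize}
\item A choice of trial functions. We multiply the span $\cN$ of the first $n$
eigenfunctions by a vortex $g=h(r)e^{i\theta}$, whose profile $h$ is that of
Ashbaugh and Benguria~\cite{AB92}. For a suitable centre of the vortex there are
$u_\pm\in\cN$ such that $gu_+$ and $\bar gu_-$ are orthogonal to the whole of
$\cN$ (Lemma~\ref{lem.winding}). For $n=1$ this is the centre of mass argument of
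Weinberger~\cite{W56}, also used in~\cite{AB92}. For general $n$ it is a
finite-dimensional relative of flux insertion in the quantum Hall
effect~\cite{Laughlin,ASS}.
\item An identity for the energy of $gu$ (Lemma~\ref{lem.identity}). It replaces
the rearrangement arguments of~\cite{AB92}. It holds for every function $u$,
which matters because $u_\pm$ are not eigenfunctions.
\item A bound on the one term of this identity which has no sign, namely the
current of $u$ around the vortex (Proposition~\ref{prop.current}). This is the
main step. It exploits the fact that $u_+-u_-$ again belongs to $\cN$.
\end{itemize}

The paper is organized as follows. Section~\ref{sec.bessel} collects
one-dimensional inequalities for the profile $h$. The energy of a vortex is
estimated in Section~\ref{sec.vortex}, and both theorems are proved in
Section~\ref{sec.eigen}. The appendix contains the proof of a lemma on Bessel
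functions.

\section{On a quotient of Bessel functions}\label{sec.bessel}

We write $\alpha=j_{0,1}$, $\beta=j_{1,1}$ and $\gamma=\beta^2-\alpha^2$, so that
\[
 \alpha^2=5.78318\ldots,\qquad\beta^2=14.68197\ldots,\qquad\gamma=8.89878\ldots
\]
For $0\le r\le1$ we define
\[
 \phi(r)=J_0(\alpha r),\qquad h(r)=c\,\frac{J_1(\beta r)}{J_0(\alpha r)}.
\]
The common zero at $r=1$ is simple, so $h$ is smooth on $[0,1]$. We choose $c>0$
such that $h(1)=1$, and we set $h(r)=1$ for $r>1$. We often use the variable
$\tau=r^2$. Primes denote derivatives in $r$, and dots denote derivatives in
$\tau$. The polynomials
\[
 \psi=1-0.44\,\tau,\qquad T=1+(1-\tau)+0.44\,(1-\tau)^2
\]
are related by $1-\tau T=(1-\tau)^2\psi$. The following lemma is proved in the
appendix.

\begin{lemma}\label{lem.bessel}
We have $h'(1)=0$, and the following bounds hold for $0<r<1$.
\begin{itemize}
\item[(i)] $h^2\le\tau T$, or equivalently $1-h^2\ge(1-\tau)^2\psi$.
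\item[(ii)] $-\dot\phi/\phi\ge\frac1{1-\tau}+\frac7{16}$.
\item[(iii)] $h^2\phi\le2\int_0^1h^2\phi\dd\tau$.
\end{itemize}
\end{lemma}

We call $f$ a \emph{coefficient of order $m\in\mathbb Z$} if $f(r)e^{im\theta}$
belongs to $H^1(\R^2)$ and has compact support. Such a function is locally
absolutely continuous on $(0,\infty)$, and $rf(r)\to0$ as $r\to0$. If $m\ne0$,
then in addition $f(r)\to0$ and $\int|f|^2r^{-1}\dd r<\infty$. Since $h\le1$, the
form
\[
 \mathsf d[f]:=\int_0^1(1-h^2)\,\phi^2\,\big|(f/\phi)'\big|^2\rdr
\]
is non-negative. It is finite because $1-h^2$ has a double zero at $r=1$. Its
kernel on $(0,1)$ consists of the multiples of $\phi$, and away from this kernel
it satisfies inequalities of Hardy type.

\begin{lemma}\label{lem.hardy}
Let $f$ be a coefficient of order $m$.
\begin{itemize}
\item[(i)] Assume that $m\neq0$, and let $k$ be a bounded real function with
$k^2\ge1-\frac94r^2$ on $(0,1)$. Then
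$\mathsf d[f]+\int_0^1(1-h^2)\frac{k^2}{r^2}|f|^2\rdr$ is bounded from below by
each of
\[
 \frac{10}3\int_0^1\frac{h^4}{r^2}|f|^2\rdr\qquad\text{and}\qquad
 \int_0^1\Big(\frac{0.33}{r^2}+2.44\Big)|f|^2\rdr .
\]
\item[(ii)] If $m=0$ and $\sigma=f(\frac12)/\phi(\frac12)$, then
$\mathsf d[f]\ge2.8\int_0^1|f-\sigma\phi|^2\rdr$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y$ be a polynomial in $\tau$ which is non-negative on $[0,1]$, and put
$\eta=f/\phi$. We have $|\eta'|^2=4\tau|\dot\eta|^2$. Expanding
$|2\tau(1-\tau)\dot\eta-y\eta|^2\ge0$ therefore gives
\[
 (1-\tau)^2|\eta'|^2\ge2(1-\tau)\,y\,\frac{\mathrm d}{\mathrm d\tau}|\eta|^2
 -\frac{y^2}\tau|\eta|^2 .
\]
Suppose that $f(a)=0$ for some $a\in[0,1)$, where $m\neq0$ if $a=0$. We multiply
by $\psi\phi^2$ and integrate by parts over $a<r<1$, with $\rdr=\frac12\dd\tau$.
The boundary term $(1-\tau)\psi y|f|^2$ vanishes at both ends. By
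Lemma~\ref{lem.bessel}\,(i) and (ii) we obtain
\begin{equation}\label{eq.riccati}
 \int_a^1(1-h^2)\phi^2|\eta'|^2\rdr\ge\int_a^1W_y\,|f|^2\rdr,
\end{equation}
where
\begin{equation}\label{def.W}
 W_y:=6\psi y+(1-\tau)\Big(\frac74\psi y-2\frac{\mathrm d}{\mathrm d\tau}(\psi y)\Big)
 -\frac{\psi y^2}\tau .
\end{equation}

To prove (i) we take $a=0$. Since $(1-h^2)k^2\ge(1-\tau)^2\psi\,(1-\frac94\tau)$,
the quantity to be estimated is at least $\int_0^1X_y|f|^2\rdr$, with
\begin{equation}\label{def.X}
 X_y:=W_y+\frac{(1-\tau)^2\,\psi\,(1-\frac94\tau)}\tau .
\end{equation}
The two bounds now follow from $h^4/r^2\le\tau T^2$ and from parts (a) and (b) of
Lemma~\ref{lem.poly} below.

For (ii), note that $\mathsf d[f]$ is unchanged when $f$ is replaced by
$f-\sigma\phi$ on $(0,1)$. Hence we may assume that $f(\frac12)=0$. On
$(\frac12,1)$ we use~\eqref{eq.riccati} with $y=1$, together with
Lemma~\ref{lem.poly}\,(c). On $(0,\frac12)$ we have
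$1-h^2\ge\frac9{16}\cdot0.89>\frac12$ and $1\ge\phi\ge1-\alpha^2r^2/4>0.638$, so
that $(1-h^2)\phi^2\ge0.2$. The first Dirichlet eigenvalue of the disk of radius
$\frac12$ is $4\alpha^2$. Thus
\[
 \int_0^{1/2}(1-h^2)\phi^2|\eta'|^2\rdr\ge0.8\,\alpha^2\int_0^{1/2}|\eta|^2\rdr
 \ge2.8\int_0^{1/2}|f|^2\rdr .\qedhere
\]
\end{proof}

The preceding proof used three explicit inequalities. In the identities below,
all decimal coefficients are exact.

\begin{lemma}\label{lem.poly}
The functions defined in \eqref{def.W} and \eqref{def.X} have the following
properties.
\begin{itemize}
\item[(a)] If $y=1+\tau/2$, then $X_y\ge\frac{10}3\tau T^2$ on $(0,1]$.
\item[(b)] If $y=(3+\tau)/4$, then $X_y\ge0.33/\tau+2.44$ on $(0,1]$.
\item[(c)] If $y=1$, then $W_y\ge2.8$ on $[\frac14,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Here $X_y=2.38+7.275\,\tau-7.25\,\tau^2+1.375\,\tau^3$. With $s=\tau-\frac12$
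we have $T=1.61-1.44s+0.44s^2$, and
\[
 3X_y-10\tau T^2=0.170125+0.43175\,s+(13.3535-24.443\,s)\,s^2+(11.704-1.936\,s)\,s^4 .
\]
For $|s|\le\frac12$ this is at least $0.17+0.43175\,s+1.13\,s^2$, a quadratic
polynomial with negative discriminant.

(b) Here $\tau X_y=0.4375+1.155\,\tau+5.82\,\tau^2-5.795\,\tau^3+1.1825\,\tau^4$, so that
\[
 \tau X_y-0.33-2.44\,\tau
 =0.03+(1-\tau)\big(0.0775-1.2075\,\tau+4.6125\,\tau^2-1.1825\,\tau^3\big).
\]
On $[0,1]$ the last bracket is at least $0.0775-1.2075\,\tau+3.43\,\tau^2$, whose
minimum is larger than $-0.029$.

(c) Here $W_y=9.07-6.04\,\tau+0.77\,\tau^2-1/\tau$. This function is concave on
$(0,1]$. Its values at $\frac14$ and at $1$ are $3.608125$ and $2.8$.
\end{proof}

\section{The energy of a vortex}\label{sec.vortex}

In this section all functions belong to $H^1(\R^2)$ and have compact support. We
write $u=(2\pi)^{-1/2}\sum_{m\in\mathbb Z}u_m(r)e^{im\theta}$ in polar
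coordinates, and we set $k_m(r)=m-Br^2/2$. For $\lambda\in\R$ we have
\begin{equation}\label{def.Q}
 Q_\lambda[u]:=\int_{\R^2}\big(|(\nabla-i\mathbf A)u|^2-\lambda|u|^2\big)\dd x
 =\sum_m\int_0^\infty\Big(|u_m'|^2+\Big(\frac{k_m^2}{r^2}-\lambda\Big)|u_m|^2\Big)\rdr .
\end{equation}
The vortex is the Lipschitz function $g=h(r)e^{i\theta}$. Its effect on the energy
is described by the non-negative form $\sA[u]:=\sum_m\mathsf a_m[u_m]$, where
\[
 \mathsf a_m[f]:=\mathsf d[f]+\int_0^1(1-h^2)\frac{k_m^2}{r^2}|f|^2\rdr
 +\int_1^\infty\Big(\gamma-\frac1{r^2}\Big)|f|^2\rdr,
\]
and by the current
\[
 \sJ(v,w):=\sum_m\int_0^\infty\frac{h^2k_m}{r^2}\,v_m\overline{w_m}\rdr .
\]
The last series converges absolutely, because $h^2/r$ is bounded. We shall
repeatedly use the classical ground state representation: if $\chi$ is smooth and
positive on $[a,b]\subset(0,\infty)$, then
\begin{equation}\label{eq.gsr}
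 \int_a^b|f'|^2\rdr=\int_a^b\Big(\chi^2\big|(f/\chi)'\big|^2
 -\frac{(r\chi')'}{r\chi}|f|^2\Big)\rdr+\Big[\frac{r\chi'}\chi|f|^2\Big]_a^b .
\end{equation}

\begin{lemma}\label{lem.identity}
For all $B\ge0$ and all $u$,
\begin{align*}
 Q_{\beta^2}[gu]&=Q_{\alpha^2}[u]-\sA[u]+2\sJ(u,u),\\
 Q_{\beta^2}[\bar gu]&=Q_{\alpha^2}[u]-\sA[u]-2\sJ(u,u).
\end{align*}
\end{lemma}

\begin{proof}
Let $f=u_m$. On $[a,b]\subset(0,1)$ we apply~\eqref{eq.gsr} to the pairs
$(f,\phi)$ and $(hf,h\phi)$. By Bessel's equation, $-(r\chi')'/(r\chi)$ equals
$\alpha^2$ in the first case and $\beta^2-r^{-2}$ in the second. The difference of
the two boundary terms is
\[
 r|f|^2\big((1-h^2)\phi'/\phi-hh'\big).
\]
This tends to zero as $r\to1$ because $h(1)=1$ and $h'(1)=0$. It is
$O(r^2|f|^2)$ as $r\to0$, so it tends to zero there too. Since $h=1$ for $r>1$,
we conclude that
\begin{multline*}
 \int_0^\infty\Big(|(hf)'|^2+\Big(\frac1{r^2}-\beta^2\Big)h^2|f|^2\Big)\rdr\\
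 =\int_0^\infty\big(|f'|^2-\alpha^2|f|^2\big)\rdr-\mathsf d[f]
 -\int_1^\infty\Big(\gamma-\frac1{r^2}\Big)|f|^2\rdr .
\end{multline*}
Multiplication by $g$ or $\bar g$ turns $u_m$ into the coefficient $hu_m$ of order
$m\pm1$. Moreover,
\[
 h^2k_{m\pm1}^2=h^2+k_m^2-(1-h^2)k_m^2\pm2h^2k_m .
\]
Inserting these two formulas in~\eqref{def.Q} and summing over $m$ proves the lemma.
\end{proof}

The current is not controlled by $\sA$ alone, since $\sA$ contains no derivatives
outside $\D$ and degenerates on $\partial\D$. It can be controlled if we add a
multiple of $Q_{\alpha^2}$ in one of the two arguments, at the price of one linear
condition on that argument. We define
\[
 \ell(w):=\int_\D h^2\phi\,w\dd x .
\]

\begin{proposition}\label{prop.current}
Let $0\le B\le\frac94$. For all $v$, and all $w$ with $\ell(w)=0$,
\[
 4|\sJ(v,w)|+0.03\,\|w\|_{L^2}^2\le\sA[v]+\sA[w]+\frac65\,Q_{\alpha^2}[w].
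\]
\end{proposition}

\begin{proof}
It suffices to prove the corresponding inequality for each order $m$. We use the
pointwise bound
\begin{equation}\label{eq.amgm}
 4\,\frac{h^2|k_m|}{r^2}\,|v_m||w_m|
 \le\frac{10}3\,\frac{h^4}{r^2}|v_m|^2+\frac65\,\frac{k_m^2}{r^2}|w_m|^2 .
\end{equation}
For $r>1$, the coefficient of $|v_m|^2$ on the right is smaller than $\gamma-r^{-2}$.

\smallskip
\emph{Orders $m\ne0$.} If $m\le-1$, then $k_m^2\ge1$. If $m\ge1$, then
$k_m^2\ge2k_m-1\ge1-Br^2$. In both cases Lemma~\ref{lem.hardy}\,(i) applies with
$k=k_m$. By its first bound, the integral of the first term on the right
of~\eqref{eq.amgm} is at most $\mathsf a_m[v_m]$. The second term is the angular
part of $\frac65Q_{\alpha^2}[w]$. With $f=w_m$, it therefore remains to show that
\begin{equation}\label{eq.remaining}
 \mathsf a_m[f]+\frac65\int_0^\infty\big(|f'|^2-\alpha^2|f|^2\big)\rdr
 \ge0.03\int_0^\infty|f|^2\rdr .
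\end{equation}
We use~\eqref{eq.gsr} with $\chi=r^{-1/2}\sin\kappa r$ on $(0,1)$, where
$\kappa^2=\frac{15}4$, and with $\chi=e^{-5r/4}$ on $(1,\infty)$. Since $f(0)=0$,
this gives
\begin{align*}
 \int_0^1|f'|^2\rdr&\ge\int_0^1\Big(\frac{15}4-\frac1{4r^2}\Big)|f|^2\rdr
 +\Big(\kappa\cot\kappa-\frac12\Big)|f(1)|^2,\\
 \int_1^\infty|f'|^2\rdr&\ge\int_1^\infty\Big(\frac5{4r}-\frac{25}{16}\Big)|f|^2\rdr
 +\frac54|f(1)|^2 .
\end{align*}
As $\kappa\cot\kappa=-0.7415\ldots>-\frac34$, the two boundary terms have a
non-negative sum. We now apply the second bound of Lemma~\ref{lem.hardy}\,(i) and
use $\frac65\alpha^2<6.94$. The left-hand side of~\eqref{eq.remaining} is then at
least $\int_0^\infty\varrho\,|f|^2\rdr$, where
\begin{align*}
 \varrho&=\frac{0.33}{r^2}+2.44+4.5-\frac{0.3}{r^2}-6.94=\frac{0.03}{r^2}
 &&\text{for }r<1,\\
 \varrho&=\gamma-\frac1{r^2}+\frac3{2r}-1.875-6.94>0.08&&\text{for }r>1 .
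\end{align*}
This proves~\eqref{eq.remaining}.

\smallskip
\emph{Order $m=0$.} We treat the regions $r>1$ and $r<1$ separately. For $r>1$ we
use~\eqref{eq.amgm} as before, and what is left over is at least
$(\gamma-1-\frac65\alpha^2)|w_0|^2\ge0.95\,|w_0|^2$.

For $r<1$ we have $k_0/r^2=-B/2$, and the condition $\ell(w)=0$ reads
$\int_0^1h^2\phi\,w_0\rdr=0$. We may thus subtract any multiple of $\phi$ from
$v_0$ in the current. With $\sigma$ chosen for $v_0$ as in
Lemma~\ref{lem.hardy}\,(ii), we obtain
\begin{equation}\label{eq.zero}
\begin{aligned}
 4\,\Big|\int_0^1\frac{h^2k_0}{r^2}v_0\overline{w_0}\rdr\Big|
 &\le2B\int_0^1|v_0-\sigma\phi|\,|w_0|\rdr\\
 &\le\mathsf d[v_0]+\frac{B^2}{2.8}\int_0^1|w_0|^2\rdr ,
\end{aligned}
\end{equation}
and $B^2/2.8<1.81$. Next, let $\omega=h^2\phi\big/\int_0^1h^2\phi\dd\tau$ and
$\mu=\int_0^1w_0\dd\tau$. Since $\int_0^1\omega w_0\dd\tau=0$, we have
\[
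 \mu=\int_0^1(w_0-\mu)(1-\omega)\dd\tau .
\]
By Lemma~\ref{lem.bessel}\,(iii), $|1-\omega|\le1$, and hence
$|\mu|^2\le\int_0^1|w_0-\mu|^2\dd\tau$. The first positive Neumann eigenvalue of
$\D$ among radial functions is $\beta^2$. Therefore
\[
 \int_0^1|w_0|^2\rdr\le2\int_0^1|w_0-\mu|^2\rdr\le\frac2{\beta^2}\int_0^1|w_0'|^2\rdr .
\]
As $\frac65(\frac12\beta^2-\alpha^2)>1.86$, it follows that
\[
 \frac65\int_0^1\big(|w_0'|^2-\alpha^2|w_0|^2\big)\rdr\ge1.86\int_0^1|w_0|^2\rdr .
\]
Together with~\eqref{eq.zero}, this gives the required inequality for $m=0$.
\end{proof}

\section{Eigenvalues of the magnetic Laplacian}\label{sec.eigen}

We abbreviate $\mathscr H=\mathscr H_{\Omega,B}$ and
$\lambda_j=\lambda_j(\Omega,B)$. Let $(e_j)_{j\ge1}$ be a corresponding
orthonormal basis of eigenfunctions, extended by zero outside $\Omega$. We fix
$n$ and put $\cN=\operatorname{span}_{\mathbb C}\{e_1,\dots,e_n\}$. We begin with
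the bound for large fields.

\begin{proof}[Proof of Theorem~\ref{thm.2}]
Let $\zeta=x_1+ix_2$, $Z_{kj}=\int_\Omega\zeta e_j\overline{e_k}\dd x$ and
$D_a=\partial_a-iA_a$ for $a=1,2$. We have
\[
 (\mathscr H-\lambda_j)\zeta e_j=-2(D_1+iD_2)e_j,\qquad
 (\mathscr H-\lambda_j)\bar\zeta e_j=-2(D_1-iD_2)e_j,
\]
and $\|(D_1\pm iD_2)e_j\|^2=\lambda_j\mp B$. Parseval's identity gives
\begin{equation}\label{eq.sum2}
 \sum_k(\lambda_k-\lambda_j)^2|Z_{kj}|^2=4(\lambda_j-B),\qquad
 \sum_k(\lambda_k-\lambda_j)^2|Z_{jk}|^2=4(\lambda_j+B).
\end{equation}
Similarly, $\langle(\mathscr H-\lambda_j)x_ae_j,x_ae_j\rangle=1$ for $a=1,2$
yields
\[
 \sum_k(\lambda_k-\lambda_j)\big(|Z_{kj}|^2+|Z_{jk}|^2\big)=4 .
\]
When we sum this over $j\le n$, the terms with $k\le n$ cancel by antisymmetry.
Furthermore, $\sum_k|Z_{kj}|^2=\|\zeta e_j\|^2=\sum_k|Z_{jk}|^2$, and so
\[
 S:=\sum_{j\le n<k}|Z_{kj}|^2=\sum_{j\le n<k}|Z_{jk}|^2 .
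\]
The Cauchy--Schwarz inequality and~\eqref{eq.sum2} now give
\[
 4n=\sum_{j\le n<k}(\lambda_k-\lambda_j)\big(|Z_{kj}|^2+|Z_{jk}|^2\big)
 \le\sqrt{4nS}\,\Big(\sqrt{\lambda_n-B}+\sqrt{\lambda_n+B}\Big).
\]
The first identity in~\eqref{eq.sum2} also shows that
$(\lambda_{n+1}-\lambda_n)^2S\le4n(\lambda_n-B)$. Eliminating $S$ completes the
proof.
\end{proof}

Next we choose the centre of the vortex. For $p\in\R^2\simeq\mathbb C$ we write
$g_p(x)=g(x-p)$.

\begin{lemma}\label{lem.winding}
There exist $p\in\R^2$ and non-zero functions $u_+,u_-\in\cN$ such that $g_pu_+$
and $\overline{g_p}\,u_-$ are both orthogonal to $\cN$ in $L^2(\Omega)$.
\end{lemma}

\begin{proof}
Let $P$ be the orthogonal projection onto $\cN$, and define $M(p)\colon\cN\to\cN$
by $M(p)u=P(g_pu)$. This operator depends continuously on $p$. As $|p|\to\infty$,
we have $g_p=-p/|p|+o(1)$ uniformly on $\Omega$, whence
\[
 \det M(p)=(-p/|p|)^n+o(1).
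\]
Thus $\det M$ has winding number $n\neq0$ along large circles, and it must vanish
at some point $p$. We take $u_+$ in the kernel of $M(p)$, and $u_-$ in the kernel
of its adjoint $u\mapsto P(\overline{g_p}\,u)$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm.1}]
By~\eqref{eq.scaling} we may assume that $\lambda_n=\alpha^2$. We have to show
that $\lambda_{n+1}\le\beta^2$. If $B>\frac94$, Theorem~\ref{thm.2} gives
\[
 \lambda_{n+1}-\alpha^2\le\alpha^2-\tfrac94+\sqrt{\alpha^4-\tfrac{81}{16}}<8.87<\gamma,
\]
so~\eqref{eq.main} holds strictly. From now on we assume that $B\le\frac94$.

Let $p$ and $u_\pm$ be as in Lemma~\ref{lem.winding}. A translation of $\Omega$
changes $\mathbf A$ by a constant vector, and the associated gauge transformation
commutes with multiplication by $g_p$. Hence we may assume that $p=0$. After
multiplying $u_+$ and $u_-$ by suitable complex numbers, not both zero, we may also
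assume that $\ell(u_+)=\ell(u_-)$. We set
\[
 v=\tfrac12(u_++u_-),\qquad w=\tfrac12(u_+-u_-).
\]
Then $\ell(w)=0$. Both $v$ and $w$ belong to $\cN$, and therefore
\begin{equation}\label{eq.negative}
 Q_{\alpha^2}[v]\le0,\qquad Q_{\alpha^2}[w]\le0 .
\end{equation}
The functions $gu_+$ and $\bar gu_-$ lie in $H_0^1(\Omega)$ and are orthogonal to
$\cN$. The variational principle, Lemma~\ref{lem.identity} and the parallelogram
law yield
\begin{equation}\label{eq.chain}
\begin{aligned}
 \frac{\lambda_{n+1}-\beta^2}2\big(\|gu_+\|^2+\|\bar gu_-\|^2\big)
 &\le\frac12\big(Q_{\beta^2}[gu_+]+Q_{\beta^2}[\bar gu_-]\big)\\
 &=Q_{\alpha^2}[v]+Q_{\alpha^2}[w]-\sA[v]-\sA[w]+4\operatorname{Re}\sJ(v,w).
\end{aligned}
\end{equation}
By Proposition~\ref{prop.current} and~\eqref{eq.negative}, the right-hand side is
at most
\[
 Q_{\alpha^2}[v]+\frac{11}5\,Q_{\alpha^2}[w]-0.03\,\|w\|^2\le-0.03\,\|w\|^2 .
\]
Since $u_+$ and $u_-$ are not both zero, it follows that
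$\lambda_{n+1}\le\beta^2$. This proves~\eqref{eq.main}.

Suppose now that $\lambda_{n+1}=\beta^2$. The last estimate forces $w=0$, so
$v\neq0$. Then~\eqref{eq.chain} and~\eqref{eq.negative} give $\sA[v]=0$. Hence
$v$ vanishes outside $\D$, and on $(0,1)$ we have $v_m=c_m\phi$ with constants
$c_m$ such that $c_mk_m\equiv0$. As $k_m$ vanishes identically only when $m=0$
and $B=0$, we conclude that $B=0$ and that $v$ is a non-zero multiple of
$\phi\,\mathbf 1_\D$.

Every element of $\cN$ is smooth in $\Omega$, whereas $\nabla v$ jumps across
$\partial\D$. Thus $\Omega\cap\partial\D=\varnothing$. Moreover,
$v\in H_0^1(\Omega)$ is continuous and has no zero in $\D$, so $\D\setminus\Omega$
has zero capacity. The spectrum of $\Omega$ is therefore the union of the spectra
of $\D$ and of $\Omega_1=\Omega\setminus\overline\D$. If $n=1$, then $\Omega_1$
has no eigenvalue below $\beta^2$, as claimed. If $n\ge2$, then
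$\lambda_{n-1}(\Omega_1,0)\le\alpha^2$ and $\lambda_n(\Omega_1,0)\ge\beta^2$. By
\eqref{eq.main} both are equalities, and we conclude by induction on $n$.

Conversely, the sets described in the theorem satisfy $\lambda_n=\alpha^2/R^2$ and
$\lambda_{n+1}=\beta^2/R^2$.
\end{proof}

\begin{remark}\label{rem.V}
Inequality~\eqref{eq.main} and Theorem~\ref{thm.2} remain true for
$\mathscr H_{\Omega,B}+V$ with a bounded potential $V\ge0$. Indeed, the
equalities in~\eqref{eq.sum2} become upper bounds, which is all that we used. If
$\int V|u|^2$ is included in $Q_\lambda[u]$, the right-hand sides in
Lemma~\ref{lem.identity} acquire the non-positive term $-\int V(1-h^2)|u|^2$, and
the right-hand side in Proposition~\ref{prop.current} can only increase.
\end{remark}

\appendix
\section{Proof of Lemma~\ref{lem.bessel}}

Bessel's equation shows that $\chi''(1)=-\chi'(1)$ for both $\chi=\phi$ and
$\chi=h\phi$. Since $\phi(1)=0\neq\phi'(1)$ and $h(1)=1$, this implies $h'(1)=0$.

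As in~\cite{AB92}, we use the product expansions of $J_0$ and $J_1$; see
\cite[Chapter XV]{Watson} for these and for the facts about zeros quoted below.
For $l\ge2$ put $a_l=\alpha^2/j_{0,l}^2$ and $b_l=\beta^2/j_{1,l}^2$. Then, with a
constant $C>0$,
\[
 \phi=(1-\tau)\prod_{l\ge2}(1-a_l\tau),\qquad
 h^2=C\tau\prod_{l\ge2}\Big(\frac{1-b_l\tau}{1-a_l\tau}\Big)^2,
\]
and Rayleigh's sums give $\sum_{l\ge2}a_l=\frac{\alpha^2}4-1$ and
$\sum_{l\ge2}b_l=\frac{\beta^2}8-1$. We have $j_{1,l}<j_{0,l+1}<j_{0,l}+\pi$ and
$j_{0,2}>5.5$. Hence $j_{1,l}/j_{0,l}<1.58<\beta/\alpha$, which means that
$a_l<b_l<1$. Consider the functions
\begin{align*}
 L&:=-\frac{\mathrm d}{\mathrm d\tau}\log\frac\phi{1-\tau}
 =\sum_{l\ge2}\frac{a_l}{1-a_l\tau},\\
 \Theta&:=-\frac{\mathrm d}{\mathrm d\tau}\log\frac{h^2}\tau
 =2\sum_{l\ge2}\Big(\frac{b_l}{1-b_l\tau}-\frac{a_l}{1-a_l\tau}\Big).
\end{align*}
Both are power series in $\tau$ with positive coefficients, so they are increasing
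and convex on $[0,1]$. Their values at the endpoints are
\[
 L(0)=\frac{\alpha^2}4-1=0.445\ldots,\quad L(1)=\frac12,\quad
 \Theta(0)=\frac{\beta^2}4-\frac{\alpha^2}2=0.778\ldots,\quad\Theta(1)=1 .
\]
Here the values at $\tau=1$ follow from $\phi''(1)=-\phi'(1)$ and $h'(1)=0$.
Statement (ii) is now clear, because $L(0)>\frac7{16}$.

To prove (i), let $\delta=1-\tau$. By convexity, $\Theta\le1-0.22\,\delta$, and
integration from $\tau$ to $1$ gives $\log(h^2/\tau)\le\delta-0.11\,\delta^2$. It
remains to check that
\[
 F(\delta):=\log(1+\delta+0.44\,\delta^2)-\delta+0.11\,\delta^2
\]
is non-negative on $[0,1]$. We compute
\[
 (1+\delta+0.44\,\delta^2)\,\frac{\mathrm dF}{\mathrm d\delta}
 =\delta\,(0.1-0.22\,\delta+0.0968\,\delta^2).
\]
The last bracket is decreasing on $[0,1]$, so $F$ first increases and then
decreases. Since $F(0)=0$ and $F(1)=\log2.44-0.89>0$, statement (i) follows.

Finally, write $h^2\phi=\delta(1-\delta)G$. The logarithmic derivative of $G$ with
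respect to $\delta$ is $\Theta+L$, which lies in $[1.2,1.5]$. If $G_0$ denotes the
value of $G$ at $\delta=0$, then $G_0e^{1.2\delta}\le G\le G_0e^{1.5\delta}$. The
function $\delta(1-\delta)e^{1.5\delta}$ attains its maximum $\frac29e$ at
$\delta=\frac23$. By Jensen's inequality,
$\int_0^1\delta(1-\delta)e^{1.2\delta}\dd\delta\ge\frac16e^{0.6}$. Consequently,
\[
 \frac{\max h^2\phi}{\int_0^1h^2\phi\dd\tau}\le\frac43\,e^{0.4}<2,
\]
which is (iii).\qed

\end{document}
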